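# Howe duality and first occurrence for the Bump–Friedberg–Ginzburg theta correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bump, Friedberg and Ginzburg constructed a theta correspondence between covers of orthogonal groups whose kernel is not a minimal representation. We prove Howe duality for it over every $p$-adic field containing the fourth roots of unity. Over number fields, we prove their conjecture on generic lifts and Lei's conjecture on non-generic lifts. We deduce that every cuspidal representation of $\widetilde{SO}_{2k+1}$ first occurs in dimension $2k+O(\sqrt k)$. The previous bound was $8k$.

## 1. Introduction

Let $F$ be a number field or a $p$-adic field containing the group $\mu_4$ of fourth roots of unity. Let $E$ be a split quadratic space of odd dimension. The four-fold cover of $SL(E)$ restricts to a cover $\widetilde{SO}(E)$, customarily called the double cover. Bump, Friedberg and Ginzburg [BFG1] constructed a small representation $\Theta$ of this group. It is not minimal once $\dim E\ge9$.

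An orthogonal decomposition $E=V\oplus W$ gives a theta correspondence. Globally, the lift $\vartheta_W(\pi)$ of a genuine cuspidal representation $\pi$ of $\widetilde{SO}(V)(\mathbb A)$ is spanned by the functions
$$h\mapsto\int_{[SO(V)]}\theta(gh)\overline{\varphi(g)}\,dg,\qquad \theta\in\Theta,\ \varphi\in\pi ,$$
where $[G]=G(F)\backslash G(\mathbb A)$.

A partition $\lambda$ *supports* a space of automorphic functions if, for some rational $\mathfrak{sl}_2$-triple $(e,h,f)$ of Jordan type $\lambda$, the Fourier coefficient along $\exp\mathfrak g_{\ge2}$ defined by $f$ does not vanish on that space. It is *maximal* if no partition strictly dominating it supports the space.

### Previous results

Take $V,W$ split, with $\dim V=2k+1$.

* Bump, Friedberg and Ginzburg [BFG2] proved the tower property, studied unramified principal series, and showed that every cuspidal $\pi$ has a nonzero lift to $\widetilde{SO}_{8k}$. They proved that $\pi$ is generic if its lift to $\widetilde{SO}_{2k+4}$ is generic, and conjectured the converse.
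* Let $\lambda=(\lambda_1,\dots,\lambda_l)$ have odd parts. Lei [L] proved that $\lambda$ supports $\pi$ if the lift to $\widetilde{SO}_{2k+2l+2}$ has a nonzero coefficient of type $(\lambda_1+2,\dots,\lambda_l+2,1)$ for a split character. He also proved a local analogue. He conjectured the converse, and that maximal partitions lift to maximal partitions [L, Conjectures 1.1 and 4.8].
* Loke and Savin [LS] determined correspondences of infinitesimal characters for the real analogue.

Howe duality is known for the classical $p$-adic correspondence [Wa, M, GT] and for several exceptional ones [GS]. To my knowledge it was open for the present correspondence.

### New results

The local theorem uses the full orthogonal groups. The representation $\Theta$ has two extensions to $\widetilde O(E)$ (see §2); fix either one. Write the maximal $\pi$-isotypic quotient of $\Theta$ as $\pi\otimes\Theta_W(\pi)$.

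**Theorem A (Howe duality).** *Let $F\supset\mu_4$ be a finite extension of $\mathbb Q_p$, for any $p$. Let $V\oplus W$ be split of odd dimension. Let $\pi$ and $\sigma$ range over the irreducible genuine representations of $\widetilde O(V)$ and $\widetilde O(W)$.*

1. *The space $\operatorname{Hom}_{\widetilde O(V)\times\widetilde O(W)}(\Theta,\pi\otimes\sigma)$ has dimension at most one.*
2. *When it is nonzero, each of $\pi$ and $\sigma$ determines the other.*
3. *$\Theta_W(\pi)$ has finite length, so it is zero or has a unique irreducible quotient. It is nonzero and irreducible when $\dim W$ is large enough in terms of $\pi$.*
4. *If $\dim V<\dim W$ and $\sigma$ occurs in the correspondence, then $\sigma\otimes\det$ does not.*

The passage from $SO$ to $O$ is necessary. If $\dim V$ is odd and $W$ is large, the two extensions of a representation of $\widetilde{SO}(V)$ both have nonzero lifts, with different central characters.

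**Theorem B.** *Let $F\supset\mu_4$ be a number field, $\dim V=2k+1\ge3$, and $V\oplus W$ split of odd dimension. Let $\pi$ be an irreducible genuine cuspidal representation of $\widetilde{SO}(V)(\mathbb A)$. Let $\lambda$ be a partition of $2k+1$ into $l$ odd parts. Suppose $\dim W=2k+1+2l+4p+q$ with $p\ge0$ and $q\in\{1,3\}$, and put*
$$\lambda'=(\lambda_1+2,\dots,\lambda_l+2,2^{2p},1^q).$$

1. *If $\lambda$ supports $\pi$, then $\lambda'$ supports $\vartheta_W(\pi)$. In particular, the lift is nonzero.*
2. *If $\lambda$ is maximal for $\pi$, then $\lambda'$ is maximal for $\vartheta_W(\pi)$.*

The case $p=0$, $q=1$ proves both forms of Lei's conjecture. Taking also $\lambda=(2k+1)$ proves the conjecture of [BFG2].

**Corollary C.** *Every maximal partition for $\pi$ has only odd parts, and its length satisfies $l\le2\sqrt{2k+1}$. In any Witt tower of even-dimensional spaces $W$ with $V\oplus W$ split, the least dimension $m(\pi)$ in which the lift is nonzero satisfies*
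$$|m(\pi)-(2k+2)|\le 2l\le4\sqrt{2k+1}.$$

Archimedean Howe duality is not treated here.

### Method

The proof of classical Howe duality in [GT] uses the doubling see-saw, which we do not have here. Instead we add many hyperbolic planes to the larger space. We show that the full lift then becomes irreducible and determines $\pi$. It embeds in an induced representation whose socle is irreducible and determines $\sigma$.

The first step adapts Howe's notion of rank [H] and Kudla's filtration [K]; for irreducibility of classical full lifts, see [CZ]. The second uses a maximal-derivative argument in the spirit of [M, GT]. The global argument follows the descent of orbits of Gomez and Zhu [GZ] and the unfoldings of [BFG2, L], arranged so that each step is an equivalence.

## 2. Notation and known facts

In §§2–6 the field is $p$-adic unless stated otherwise. Representations are smooth, and *genuine* means that $\mu_4$ acts by a fixed faithful character. We use the basic theory of Jacquet modules for covering groups [KS].

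We also use that a representation of a $p$-adic vector group is the space of compactly supported sections of a sheaf on the dual group. The stalks are the twisted coinvariants [BZ].

### Unipotent groups

Isotropic subspaces are understood to be totally isotropic. Identify $\mathfrak{so}(E)$ with $\wedge^2E$ by $(a\wedge b)e=\langle b,e\rangle a-\langle a,e\rangle b$.

For isotropic $L$, choose a decomposition $E=L\oplus E_0\oplus L^*$. The stabilizer $P_L$ has Levi factor $GL(L)\times O(E_0)$ and unipotent radical $U_L=U_L(E)=\exp(L\wedge L^\perp)$. Fix a nontrivial additive character $\psi$. For $S\in\operatorname{Hom}(L,E_0)$, define a character of $U_L$ by
$$\psi_S(\exp(x\wedge e))=\psi(\langle Sx,e\rangle).$$
Write $\Pi_{L,S}$ for the unnormalized $(U_L,\psi_S)$-coinvariants of $\Pi$, and $\Pi_L=\Pi_{L,0}$. When $L=Fx$ and $Sx=y$, write $U_x$ and $\Pi_{x,y}$. Call $\Pi$ *null* if $\Pi_{x,y}=0$ whenever $\langle y,y\rangle\ne0$.

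### Covers

Define $\widetilde O(E)$ by pulling back the four-fold cover of $SL(E\oplus F)$ along $g\mapsto(g,\det g)$. Unipotent subgroups lift canonically.

If $E_1\perp E_2$, then $\widetilde O(E_1)$ and $\widetilde O(E_2)$ commute. Indeed, commutators are Hilbert symbols of determinants [BLS], and $(-1,-1)_4=1$ because $-1$ is a square. In particular, the blocks of a Levi subgroup commute. We may therefore use the usual notation $\times$ and $\rtimes$ for normalized induction.

The commutator on $\widetilde{GL}_1$ is the quadratic Hilbert symbol. Two opposite long root subgroups generate the metaplectic group $Mp_2$, which contains $-1\in\mu_4$.

Let $\varpi$ be a uniformizer. Let $z_L$ be the fourth power of a lift of the scalar $\varpi\in GL(L)$. It is independent of the lift and central in the covering Levi subgroup. The *exponent* of $\alpha\in\mathbb C^\times$ is the real number $e$ with $|\alpha|=|\varpi^4|^e$.

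### Theta representations

Let $E$ be split of dimension $N=2n+1$. The lifts of $-1_E$ are central, so $\Theta$ has two extensions to $\widetilde O(E)$, differing by $\det$. We write $\Theta_E$ for either one. We take the following from [BFG1, §§2–4, especially Theorems 2.3 and 4.2(i)].

**(T1)** There is an irreducible unitary genuine representation $\xi$ of $\widetilde{GL}_1$ such that, with $\xi_x=\xi|\cdot|^{x/2}$, the normalized Borel Jacquet module of $\Theta_E$ is $\xi_{-n}\otimes\cdots\otimes\xi_{-1}$. For $\dim L=r$, the normalized Jacquet module along $U_L$ is
$$Z[-n,r-n-1]\otimes\Theta_{E_0}.$$
Here $Z[a,b]$ is the irreducible representation of $\widetilde{GL}_{b-a+1}$ with Borel Jacquet module $\xi_a\otimes\xi_{a+1}\otimes\cdots\otimes\xi_b$.

**(T2)** The automorphic theta representation is the restricted tensor product of the local ones. Its $(U_x,\psi_y)$-coefficients vanish when $\langle y,y\rangle\ne0$.

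Since $\delta_{P_L}=|\det|^{N-r-1}$, (T1) gives:
$$z_L\text{ acts on }\Theta_L\text{ by a scalar of exponent }r(N-r-2)/4.\tag{2.1}$$

The exceptional condition defining $\Theta$ says that $\xi\otimes\xi$ restricts to the torus of $Mp_2$ as a sum of characters $\gamma_\psi\chi$, where $\gamma_\psi$ is the Weil factor and $\chi^2=1$. The rank-one theory [KP, §I.2] therefore gives the following.

**(R)** For real $x-y$, the standard intertwining operator $\xi_x\times\xi_y\to\xi_y\times\xi_x$ is holomorphic except for a simple pole at $x=y$. Its composite with the opposite operator is a scalar function of $x-y$. This function has a double pole at $0$, simple zeros at $\pm1$, and no other real zeros or poles.

In particular, $\xi_x\times\xi_y$ is irreducible for integers with $|x-y|\ge2$. Also $\xi_x\times\cdots\times\xi_x$ is irreducible: every rank-one Plancherel measure vanishes, so the $R$-group is trivial, and the Knapp–Stein theorem for covers [Luo] applies.

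**Lemma 2.1.** *The representation $\Theta$ is null. The Whittaker coinvariants of $Z[a,a+1]$ have dimension one.*

*Proof.* The first statement is in [BFG1] at least for odd residue characteristic. The following argument covers all cases.

Realize the local data at a place $v$ of a number field $F'\supset\mu_4$. Suppose $\Theta_v$ is not null. Then it has a nonzero vector which, as a section over the dual of $U_x$, is supported on anisotropic vectors. Complete it to a nonzero pure tensor $\theta$. By (T2) and the support condition, all Fourier coefficients of $\theta$ along $U_x$ vanish at every $g$ with $g_v=1$. Thus $\theta$ vanishes at all such $g$. Weak approximation gives $\theta=0$, a contradiction.

For the second statement, put $d=[F^\times:F^{\times2}]$, so that $(\dim\xi)^2=d$. The restriction of $Z[a,a+1]$ to $Mp_2$ is a finite sum of conjugate irreducible representations. Their Jacquet modules consist of characters $\gamma_\psi\chi|\cdot|^{-1/2}$, so they are even Weil representations. Conjugation by $GL_2$ shows that all $d$ even Weil representations occur. Each has a one-dimensional Jacquet module, so each occurs once. Exactly one is $\psi$-generic, and its Whittaker space is a line. ∎

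## 3. Twisted Jacquet modules

The first lemma uses the Fourier–Jacobi functor (compare [We]). It applies to any quadratic space containing an isotropic plane.

**Lemma 3.1.** *Let $\dim E=N\ge5$, and let $K=Fx\oplus Fy$ be an isotropic plane. Let $\Pi\ne0$ be a genuine null representation of $\widetilde{SO}(E)$.*

*(a) $U_K$ acts trivially on $\Pi_{x,y}$.*

*(b) $z_K$ has an eigenvector in $\Pi_K$ whose eigenvalue has exponent $(N-4)/2$.*

*Proof.* Write $E=K\oplus E'\oplus K^*$, with dual basis $x^*,y^*$, and put $K'=Fx\oplus Fy^*$. The group $U_{K'}$ is a Heisenberg group with centre $C=\exp F(x\wedge y^*)$. By the Stone–von Neumann theorem,
$$\Pi_{C,\psi}=\omega\otimes\Pi',$$
where $\omega$ is the Heisenberg–Weil representation and $\Pi'$ is a representation of a finite central cover of $SL(K')$. The kernel of this cover acts by scalars.

The group $U_x$ is the product of $C$, $\exp(x\wedge E')$ and the root subgroup $A=\exp F(x\wedge y)$ of $SL(K')$. In the Schrödinger model, the $\exp(x\wedge E')$-coinvariants of $\omega$ are given by evaluation at zero. On this line $A$ acts trivially, and $z_K$ acts with exponent $\frac12\dim E'$. Hence
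$$\Pi_{x,\,y+ay^*}\cong\Pi'_{A,\psi(a\,\cdot)}.$$
The left side vanishes for $a\ne0$, so $A$ acts trivially on $\Pi'$. Its conjugates generate $SL(K')$, so the whole cover acts on $\Pi'$ by roots of unity. Taking $a=0$, we find that $z_K$ acts on $\Pi_{x,y}$ by a scalar of exponent $(N-4)/2$.

The group $U_K$ acts smoothly on $\Pi_{x,y}$ and is contracted by $z_K$. The stabilizer of a vector in $U_K$ is thus open and normalized by $z_K$, so it is all of $U_K$. This proves (a).

Next, $\Pi_{x,y}\ne0$. Otherwise, by Witt's theorem and nullity, $U_x$ would act trivially on $\Pi$. So would its conjugates, and hence $-1\in\mu_4$, contradicting genuineness.

Finally, view $\Pi_K$ as a space of sections over the dual of $C$. By (a), its stalks away from zero are the spaces $\Pi_{x,ay}$. They are conjugate under $\widetilde{GL}(K)$, so $z_K$ acts on all of them by the same scalar. Any nonzero section supported away from zero proves (b). ∎

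The next lemma is a form of root exchange [GRS]. Let $\Pi$ be any representation of $\widetilde O(E)$. Let $S\in\operatorname{Hom}(L,E_0)$, and write $L=Fx\oplus L'$ with $y=Sx\ne0$. Put
$$M=\Pi_{U_x\cap U_L,\psi_S},\qquad U'=\exp\big(L'\wedge(L'\oplus(E_0\cap y^\perp))\big).$$
The characters of $U_x$ extending $\psi_S|_{U_x\cap U_L}$ are indexed by $y'\in y+L'$. So $M$ is a space of sections over $y+L'$, with stalks $\Pi_{x,y'}$, and $\Pi_{L,S}$ is a quotient of $M$.

**Lemma 3.2.** *We have $\Pi_{L,S}\cong(\Pi_{x,y})_{U',\psi_S}\otimes|\det_{L'}|$, equivariantly for the cover of the stabilizer of $S$ in $GL(L')\times O(E_0)$.*

*Proof.* The group $U_L$ acts transitively on $y+L'$ by translations. The stabilizer of $y$ is $(U_x\cap U_L)U'$. Thus $M$ is compactly induced from $\Pi_{x,y}$, and integration over $L'$ identifies the coinvariants. The determinant is the change in Haar measure on $L'$. ∎

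Suppose now that $L=X\oplus L''$ and $S=S_1\oplus S_2$. Suppose $S_1$ maps $X$ isomorphically onto a nondegenerate subspace orthogonal to $S_2(L'')$. Applying Lemma 3.2 successively to a basis of $X$ with orthogonal images gives
$$\Pi_{L,S}\cong(\Pi_{X,S_1})_{L'',S_2}\otimes|\det\nolimits_{L''}|^{\dim X}.\tag{3.1}$$
The outer coinvariants are taken in the orthogonal group of $(X\oplus S_1X\oplus X^*)^\perp$.

For injective $S$, the invariance in the next lemma goes back to [BFG2] and [L, Proposition 4.5].

**Lemma 3.3.** *Let $S\in\operatorname{Hom}(L,E_0)$ and $I=S(L)$.*

*(a) $\Theta_{L,S}=0$ unless $I$ is isotropic.*

*(b) If $I$ is isotropic, $U_I(E_0)$ acts trivially on $\Theta_{L,S}$. Thus $\Theta_{L,S}$ is a quotient of $\Theta_{L\oplus I}$.*

*(c) If moreover $S$ is injective and $E_0=I\oplus E''\oplus I^*$, then $\Theta_{L,S}\cong\Theta_{E''}$ as a representation of $\widetilde O(E'')$.*

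*Proof.* If some $y=Sx$ is anisotropic, all stalks of $M$ vanish. This proves (a).

For (b), let $y=Sx\ne0$ and $e\in E_0\cap I^\perp$. For $y'\in y+L'$, put $u_{y'}=\exp(y'\wedge e)$. This element fixes every point of $y+L'$, and acts trivially on the stalk at $y'$ by Lemma 3.1(a). So it fixes any given section in a neighbourhood of $y'$. Partitioning supports, we write every element of $M$ as a finite sum of sections, each fixed by some $u_{y'}$.

Now $u_{y'}u_y^{-1}$ lies in $U_L\cap U_{L\oplus I}$, where $\psi_S$ is trivial. So all the $u_{y'}$ act in the same way on $\Theta_{L,S}$, and $u_y$ acts trivially there. As $x$ and $e$ vary, the elements $u_y$ generate $U_I(E_0)$. This proves (b).

For $\dim L=1$, (c) follows from (b), (T1) and Lemma 2.1. In general apply Lemma 3.2. The subgroup $\exp(L'\wedge y)$ of $U'$ acts trivially on $\Theta_{x,y}$, and $\psi_S$ is trivial on it. What remains is the $(L',S|_{L'})$-module of the smaller theta representation $\Theta_{x,y}$. Induction finishes the proof. ∎

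## 4. Irreducibility for large $W$

Write $c=\dim V$, $m=\dim W$ and $N=c+m$. Either of $c,m$ may be the odd one. Assume $m\ge4c+8$. Then we can write
$$W=X\oplus Y\oplus D\oplus X^*,$$
where $X$ is isotropic of dimension $c$, and $Y$ is isometric to $V$ with its form negated. The space $D$ is split of odd dimension.

Fix an isomorphism $S:X\to Y$. Let $R\cong O(Y)$ be its stabilizer in $GL(X)\times O(Y)$. Then
$$\mathcal F(\Sigma)=\Sigma_{X,S}$$
is an exact functor from representations of $\widetilde O(W)$ to representations of $\widetilde R\times\widetilde O(D)$.

**Lemma 4.1.** *We have $\mathcal F(\Theta_W(\pi))\cong\pi^\dagger\otimes\Theta_D$. Here $\Theta_D$ is independent of $\pi$, the representation $\pi^\dagger$ is irreducible, and $\pi\mapsto\pi^\dagger$ is injective.*

*Proof.* Under $U_X(E)$, the space $\mathcal F(\Theta)$ consists of sections over $\operatorname{Hom}(X,V)$, with stalks $\Theta_{X,S+T}$. By Lemma 3.3(a), the sheaf is supported on the maps $T$ satisfying
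$$\langle Tx,Tx'\rangle=-\langle Sx,Sx'\rangle.\tag{4.1}$$
These form one free $O(V)$-orbit. By Lemma 3.3(c), the stalk at such a $T$ is $\Theta_D$.

The stabilizer $\Delta$ of $T$ in $O(V)\times R$ is the graph of an isomorphism $R\to O(V)$. Its cover commutes with $\widetilde O(D)$, so it acts on the stalk by a genuine character $\eta$. Hence
$$\mathcal F(\Theta)\cong\operatorname{ind}_{\widetilde\Delta}^{\widetilde O(V)\widetilde R}(\eta)\otimes\Theta_D .$$
Now use $\Theta_W(\pi)=(\Theta\otimes\pi^\vee)_{\widetilde O(V)}$. This gives the formula, with $\pi^\dagger(a)=\eta(a'a)\pi^\vee(a')$ for any $a'\in\widetilde O(V)$ such that $a'a\in\widetilde\Delta$. ∎

**Lemma 4.2.** *Let $m$ be large enough in terms of $V$ and $\pi$, and let $K\subset W$ be an isotropic plane. On $\Theta_W(\pi)_K$, the operator $z_K$ satisfies a nonzero polynomial whose roots all have exponent at least $(N-4)/2$.*

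*Proof.* The $U_K(W)$-coinvariants of $\Theta$ are sections over $\operatorname{Hom}(K,V)$, with stalks $\Theta_{K,T}$. They are supported on maps with isotropic image. Filter by the rank $j\in\{0,1,2\}$ of $T$, with graded pieces $\Omega_j$. It suffices to treat each $(\Omega_j\otimes\pi^\vee)_{\widetilde O(V)}$.

On $\Omega_0=\Theta_K$, the exponent is $(N-4)/2$ by (2.1).

Let $j\ge1$, and fix an isotropic subspace $I\subset V$ of dimension $j$, if there is one. Then $\Omega_j$ is induced from the $\widetilde P_I$-module $\Omega_I$ of sections over $\{T:T(K)=I\}$. By Lemma 3.3(b), $U_I(V)$ acts trivially on $\Omega_I$. By the same lemma and (2.1), $z_Kz_I=z_{K\oplus I}$ acts on $\Omega_I$ by a scalar $\alpha$ of exponent $(j+2)(N-j-4)/4$.

Frobenius reciprocity identifies the coinvariants in question with
$$\big(\Omega_I\otimes(\pi^\vee)_I\otimes\delta_{P_I}^{-1}\big)_{\widetilde P_I}.$$
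Here $z_K$ acts as $\alpha$ times the action of $z_I$ on $(\pi^\vee)_I\otimes\delta_{P_I}^{-1}$. This last module has finite length and does not depend on $W$. So the exponents are $(j+2)N/4+O_\pi(1)$, which exceed $(N-4)/2$ for large $N$. ∎

**Proposition 4.3.** *For $m$ large enough in terms of $V$ and $\pi$, the representation $\Theta_W(\pi)$ is irreducible.*

*Proof.* By Lemma 4.1 and exactness, it suffices to show that $\mathcal F(\Sigma)\ne0$ for every nonzero subquotient $\Sigma$.

Consider pairs $(X',S')$ in $W$ such that $S'$ is injective with nondegenerate image, $\dim X'\le c$, and $\Sigma_{X',S'}\ne0$. We allow $X'=0$. Choose a pair with $j=\dim X'$ maximal.

Suppose $j=c$. The corresponding coinvariants of $\Theta$ are nonzero, so (4.1) has a solution for $S'$. By Witt's theorem, $(X',S')$ is conjugate to $(X,S)$, and we are done.

Suppose $j<c$. Then $\Pi=\Sigma_{X',S'}$ is a nonzero genuine representation of the orthogonal group of a space of dimension $m-3j\ge8$. It is null, by (3.1) and the maximality of $j$. Choose an isotropic plane $K$ in that space.

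By Lemma 3.1(b), $z_K$ has an eigenvector in $\Pi_K$ with exponent $(m-3j-4)/2$. Put $L=X'\oplus K$. By (3.1), $z_K$ has an eigenvector $w\in\Sigma_{L,S'\oplus0}$ with exponent
$$\frac{m-3j-4}{2}+2j=\frac{m+j-4}{2}<\frac{N-4}{2}.$$

The group $B=\exp(K\wedge X'^*)$ stabilizes $S'\oplus0$ and is contracted by $z_K$. It therefore fixes $w$. Since $B$ is a union of compact subgroups, $w$ has nonzero image in the $B$-coinvariants.

Finally, $U_K=\exp(K\wedge L^\perp)B$, and $\psi_{S'\oplus0}$ is trivial on the first factor. So these $B$-coinvariants are a quotient of $\Sigma_K$. This contradicts Lemma 4.2. ∎

## 5. Socles of induced representations

A *word* of a representation of $\widetilde{GL}_r$ is a sequence $(x_1,\dots,x_r)$ such that $\xi_{x_1}\otimes\cdots\otimes\xi_{x_r}$ occurs in its normalized Borel Jacquet module. Its *degree* is $r$. Empty segments are omitted from products.

The next lemma belongs to Zelevinsky's theory, extended to covers in [KLZ]. We derive what we need from (R).

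**Lemma 5.1.** *Let $a,x,a_i\le b$ be integers.*

*(a) If $x\ne a-1$, then $\xi_x\times Z[a,b]\cong Z[a,b]\times\xi_x$.*

*(b) There is a map $\xi_{a-1}\times Z[a,b]\to Z[a,b]\times\xi_{a-1}$ whose kernel is zero or $Z[a-1,b]$.*

*(c) The product $Z[a_1,b]\times\cdots\times Z[a_k,b]$ is irreducible.*

*Proof.* Put $Z=Z[a,b]$. Let $A(s):Z\times\xi_{x+s}\to\xi_{x+s}\times Z$ be the standard intertwining operator, and $B(s)$ the opposite one. Both are restrictions of products of rank-one operators.

(a) For $x<a-1$ this is immediate from (R). Let $a\le x\le b$. Let $\alpha$ and $\beta$ be the indicators of $x=a$ and $x=b$. By (R), each operator has at most a simple pole at $0$, and $s^{\alpha+\beta}A(s)B(s)$ tends to a nonzero scalar.

The intertwining integral is entire on functions supported in the open double coset. So a residue of $A$ makes $\xi_x\otimes Z$ occur in the contribution of the closed double coset to the Jacquet module. That contribution is $\xi_a\otimes(Z[a+1,b]\times\xi_x)$. Hence $A$ has a pole only if $x=a$. Similarly, $B$ has a pole only if $x=b$. Thus $s^\alpha A(s)$ and $s^\beta B(s)$ are holomorphic at $0$, and their values there are isomorphisms.

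(b) Take $B(0)$ with $x=a-1$. Its image is nonzero, so it has the word $(a,\dots,b,a-1)$. Adjacent letters differing by at least two may be interchanged, because the corresponding rank-one induced representation is irreducible. So the image has every word of $\xi_{a-1}\times Z$ except possibly $(a-1,a,\dots,b)$. Each word occurs once, which proves (b).

(c) Call the product $\tau$, and put $\tau^-=\prod_iZ[a_i,b-1]$. By induction on the degree, $\tau^-$ is irreducible. Each $Z[a_i,b]$ is a submodule of $Z[a_i,b-1]\times\xi_b$ and a quotient of $\xi_b\times Z[a_i,b-1]$. Moving the factors $\xi_b$ by (a), we get
$$\xi_b^{\times k}\times\tau^-\twoheadrightarrow\tau\hookrightarrow\tau^-\times\xi_b^{\times k}.$$
The irreducible representation $\tau^-\otimes\xi_b^{\times k}$ occurs once in the Jacquet module of the right side. By Frobenius reciprocity and second adjointness, it occurs in the Jacquet module of every nonzero submodule and every nonzero quotient of $\tau$. So $\tau$ is irreducible. ∎

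**Proposition 5.2.** *Let $a\le b<0$ be integers, and let $\sigma$ be an irreducible genuine representation of $\widetilde O(W)$. Then $Z[a,b]\rtimes\sigma$ has an irreducible socle. For fixed $a,b$, this socle determines $\sigma$.*

*Proof.* Let $\mathcal S$ be the set of products in Lemma 5.1(c), including the empty product. Being irreducible, they do not depend on the order of their factors. They are therefore determined by their cuspidal supports.

Call an irreducible $\sigma_0$ *reduced* if none of its Jacquet modules has a constituent
$$\xi_{x_1}\otimes\cdots\otimes\xi_{x_t}\otimes\xi_b\otimes\sigma',\qquad t\ge0,\quad x_i\in\mathbb Z_{\le b}.$$

Suppose $\sigma$ is not reduced. Decomposing its Jacquet module by the central characters of the torus factors, we find an irreducible quotient of this form. So there is an embedding
$$\sigma\hookrightarrow\xi_{x_1}\times\cdots\times\xi_{x_t}\times Z[a',b]\rtimes\sigma'$$
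with $a',x_i\le b$ and $\sigma'$ irreducible. If $t>0$, Lemma 5.1(a) or (b), applied to $\xi_{x_t}\times Z[a',b]$, gives another such embedding with smaller $t$. So we may take $t=0$. By induction on $\dim W$, every irreducible $\sigma$ embeds in some $\tau\rtimes\sigma_0$ with $\tau\in\mathcal S$ and $\sigma_0$ reduced.

We claim that every such $\tau\rtimes\sigma_0$ has an irreducible socle, which determines $(\tau,\sigma_0)$. Let $\tau$ have $k$ factors. By the geometric lemma, the Jacquet modules of $\tau\rtimes\sigma_0$ along the groups $U_L$ are built from terms
$$(\tau_1\times\tau_3^*\times\rho)\otimes(\tau_2\rtimes\sigma'').$$
Here $\tau_1\otimes\tau_2\otimes\tau_3$ and $\rho\otimes\sigma''$ run over constituents of Jacquet modules of $\tau$ and $\sigma_0$. The operation $*$ negates real exponents.

Suppose such a term contains $\tau'\otimes\sigma'$, where $\tau'\in\mathcal S$ has $k'$ factors. Since $b<0$, the factor $\tau_3$ is absent. Since $\sigma_0$ is reduced, $\xi_b$ is not in the support of $\rho$. Counting copies of $\xi_b$ gives $k'\le k$.

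If $k'=k$, then $\tau_2$ is absent too, because every word of $\tau$ ends in $b$. In that case $\deg\tau'\ge\deg\tau$, with equality only for the term $\tau\otimes\sigma_0$, which occurs once.

Every irreducible submodule of $\tau\rtimes\sigma_0$ has $\tau\otimes\sigma_0$ in its Jacquet module. So the socle is irreducible. We recover $\tau\otimes\sigma_0$ from its Jacquet modules by first maximizing $k'$ and then minimizing $\deg\tau'$. This proves the claim.

Finally, $Z[a,b]\rtimes\sigma$ embeds in $(Z[a,b]\times\tau)\rtimes\sigma_0$, and $Z[a,b]\times\tau\in\mathcal S$. So its socle is irreducible and determines $Z[a,b]\times\tau$ and $\sigma_0$. These determine $\tau$, and hence $\sigma=\operatorname{soc}(\tau\rtimes\sigma_0)$. ∎

## 6. Proof of Theorem A

Put $W'=L\oplus W\oplus L^*$, with $r=\dim L$ large. Let $\Theta'$ be the theta representation of $\widetilde O(V\oplus W')$ whose Jacquet module in (T1) has second factor $\Theta$.

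The square roots of the modulus characters of $P_L$ in $O(V\oplus W')$ and in $O(W')$ differ by $|\det|^{\dim V/2}$. So the normalized Jacquet module of $\Theta'$ along $U_L(W')$ surjects onto $Z\otimes\Theta$, where
$$Z=Z[b-r+1,b],\qquad b=\frac{\dim V-\dim W-1}{2}.$$

By Proposition 4.3, $\Theta'_{W'}(\pi)$ is irreducible for large $r$. Its Jacquet module has finite length and surjects onto $Z\otimes\Theta_W(\pi)$. Hence $\Theta_W(\pi)$ has finite length.

Parts (1) and (2) are symmetric in $V$ and $W$. We may therefore assume $\dim V<\dim W$, so that $b<0$. Frobenius reciprocity gives an injection
$$\operatorname{Hom}(\Theta,\pi\otimes\sigma)\hookrightarrow\operatorname{Hom}_{\widetilde O(W')}\big(\Theta'_{W'}(\pi),\,Z\rtimes\sigma\big).$$
By Propositions 4.3 and 5.2, the right side has dimension at most one. This proves (1). If it is nonzero, then
$$\Theta'_{W'}(\pi)\cong\operatorname{soc}(Z\rtimes\sigma).\tag{6.1}$$
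The left side determines $\pi$ by Lemma 4.1, and the right side determines $\sigma$ by Proposition 5.2. Given two pairs that occur, choose $r$ large enough for both. This proves (2) and completes (3).

For (4), suppose that $\sigma$ and $\sigma\otimes\det$ both occur. Then $\sigma$ occurs for both $\Theta$ and $\Theta\otimes\det$. Apply (6.1) and Lemma 4.1 to $\Theta'$ and to $\Theta'\otimes\det$. As a representation of $\widetilde O(D)$, the space $\mathcal F(\operatorname{soc}(Z\rtimes\sigma))$ is a nonzero multiple of both $\Theta_D$ and $\Theta_D\otimes\det$. These have different central characters because $\dim D$ is odd, a contradiction. ∎

## 7. Descent of graded nilpotent elements

A *datum* on $W$ is a grading $W=\bigoplus_{j\in\mathbb Z}W_j$ together with $f\in\mathfrak{so}(W)$, such that:

* $W_i\perp W_j$ unless $i+j=0$;
* $fW_j\subset W_{j-1}$;
* $f$ is injective on $W_j$ for $j>0$.

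Let $U$ be the unipotent group whose Lie algebra is the part of $\mathfrak{so}(W)$ of positive degree. It has the character $\psi_f(\exp(a\wedge b))=\psi(\langle fa,b\rangle)$. An $\mathfrak{sl}_2$-triple with odd parts gives a datum, graded by $h/2$, and then $(U,\psi_f)$ defines its usual Fourier coefficient.

The *descent* of a datum is $\nabla W=W/\ker f^2$, with the nondegenerate form $-\langle fw,fw'\rangle$. Its part of degree $j$ is the image of $W_{j+1}$, and its nilpotent element $\nabla f$ is induced by $-f$. We have
$$\operatorname{rk}(\nabla f)^i=\operatorname{rk}f^{i+2}\quad(i\ge0),\qquad \operatorname{rk}f^2=2\sum_{j\ge2}\dim W_j+r_0,\tag{7.1}$$
where $r_0$ is the rank of the form $\langle fx,fx'\rangle$ on $W_1$.

### The reduction step

Let $s\ge1$ be the top degree. Put $W^j=\bigoplus_{|i|\le j}W_i$ and $U^j=U\cap SO(W^j)$. We construct subspaces $V^j\subset V$ downward from $V^s=V$, and write $E^j=V^j\oplus W^j$.

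At level $j$, put $L=W_j$ and $E_0=V^j\oplus W^{j-1}$. Then $U^j=U_L(W^j)\rtimes U^{j-1}$. The characters of $U_L(E^j)$ that agree with $\psi_f$ on $U_L(W^j)$ are the $\psi_{f+T}$ with $T\in\operatorname{Hom}(L,V^j)$. Each is fixed by $U^{j-1}$, since that group fixes $W_{j-1}$ pointwise.

By Lemma 3.3(a), only those $T$ matter for which $I=(f+T)L$ is isotropic. For $j\ge2$, this means that $T(L)$ is isotropic. There are three cases.

**Case 1: $j\ge2$ and $Tx=0$ for some $x\ne0$.** Since $f^2x\ne0$, there is $w\in W_{2-j}$ with $\langle f^2x,w\rangle\ne0$. We have $fx\in I$ and $w\perp I$. So $\exp F(fx\wedge w)$ lies in $U^{j-1}\cap U_I(E_0)$, and $\psi_f$ is nontrivial on it. By Lemma 3.3(b), the $(U^{j-1},\psi_f)$-coinvariants of $\Theta_{L,f+T}$ vanish.

**Case 2: $j\ge2$ and $T=T_j$ is injective.** Put $J=T(L)$ and choose a decomposition $V^j=J\oplus V^{j-1}\oplus J^*$. Let $Y\in J^*\wedge f(L)$ be the element with $Y(Tx)=-fx$, and put $\gamma=\exp Y=1+Y$.

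Then $\gamma(f+T)=T$. The element $\gamma$ fixes $V^{j-1}$ and commutes with $SO(V^{j-1})\times U^{j-1}$. Being unipotent, it also commutes with the cover of that group. Since $\gamma Tx=Tx-fx$, we have
$$\gamma n\gamma^{-1}\in U_J(E_0)\,\kappa(n)\qquad(n\in U_J(V^j)).\tag{7.2}$$
Here $\kappa:U_J(V^j)\to U_{W_{j-1}}(E^{j-1})$ is the homomorphism with differential
$$Tx\wedge v\mapsto-fx\wedge v\quad(v\in V^{j-1}),\qquad Tx\wedge Tx'\mapsto fx\wedge fx'.$$
Its image commutes with $U^{j-2}$.

**Case 3: $j=1$.** The condition on $T=T_1$ is
$$\langle T_1x,T_1x'\rangle=-\langle fx,fx'\rangle\qquad(x,x'\in W_1).\tag{7.3}$$

**Proposition 7.1.** *Let $F$ be $p$-adic, with $\dim V$ of either parity. If $\Theta_{U,\psi_f}\ne0$, then $\operatorname{rk}f^2\le\dim V$.*

*Proof.* We may assume $s\ge1$. Suppose $(\Theta_{E^j})_{U^j,\psi_f}\ne0$ with $j\ge2$. One of its stalks over $\operatorname{Hom}(L,V^j)$ is nonzero, and it must fall under Case 2. By Lemma 3.3(c), the element $\gamma$ identifies this stalk with $(\Theta_{E^{j-1}})_{U^{j-1},\psi_f}$.

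We thus reach $j=1$ and obtain a solution of (7.3). Hence $r_0\le\dim V^1=\dim V-2\sum_{j\ge2}\dim W_j$. Now use (7.1). ∎

## 8. Transfer of global Fourier coefficients

Let $F\supset\mu_4$ be a number field, and fix a finite place $v$. We use smooth automorphic forms.

A *theta family* on $E$ is a nonzero space $\mathcal A$ of smooth genuine functions on $SO(E)(F)\backslash\widetilde{SO}(E)(\mathbb A)$, of uniform moderate growth, which is stable under right translation and is a multiple of $\Theta_{E,v}$ at $v$. The automorphic theta representation is one. Put
$$\phi^{L,S}(g)=\int_{[U_L]}\phi(ug)\overline{\psi_S(u)}\,du.$$

The next lemma shows that an unfolded integral cannot vanish identically through cancellation.

**Lemma 8.1.** *Let $\iota:G\to P_L\cap SO(E)$ be a homomorphism of $F$-groups. Let $\mathcal Y\subset\operatorname{Hom}(L,E_0)$ be a finite union of $G(F)$-orbits lying in distinct $G(\mathbb A)$-orbits. Assume that $G$ and the stabilizers $G_S$, for $S\in\mathcal Y$, are connected and have no nontrivial algebraic characters. Let $\mathcal B$ be a right-translation-stable space of continuous, rapidly decreasing, genuine functions on the pulled-back cover of $[G]$. Then*
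$$P(\phi,\beta)=\int_{[G]}\sum_{S\in\mathcal Y}\phi^{L,S}(\iota g)\overline{\beta(g)}\,dg$$
*vanishes on $\mathcal A\times\mathcal B$ if and only if, for every $S\in\mathcal Y$, so does*
$$P_S(\phi,\beta)=\int_{[G_S]}\phi^{L,S}(\iota g)\overline{\beta(g)}\,dg.$$

*Proof.* The usual estimate of Fourier coefficients by derivatives shows that $\sum_{S\in\mathcal Y}|\phi^{L,S}(\iota g)|$ has moderate growth. It is $G(F)$-invariant, so its product with $|\beta|$ is bounded. The groups $G$ and $G_S$ are unimodular, and $[G]$ and $[G_S]$ have finite volume. So we may unfold:
$$P(\phi,\beta)=\sum_{S\in G(F)\backslash\mathcal Y}\ \int_{G_S(\mathbb A)\backslash G(\mathbb A)}P_S(\iota(g)\phi,\,g\beta)\,dg .$$
The integrands are continuous and integrable. This proves one direction.

Suppose $P=0$. Replacing $\phi$ by its right translate by $u\in U_L(\mathbb A)$ multiplies the integrand by $\psi_{g^{-1}S}(u)$. Push the integrands forward by $g\mapsto g^{-1}S$, and add them. We get a finite complex measure on $\operatorname{Hom}(L,E_0)(\mathbb A)$ whose Fourier transform is zero, so the measure is zero.

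The orbit maps are continuous injections of $\sigma$-compact spaces with disjoint images. Hence each integrand vanishes almost everywhere. By continuity it vanishes at $g=1$. ∎

**Lemma 8.2.** *Let $\mathcal A$ be a theta family, $\phi\in\mathcal A$, and $I=S(L)$.*

*(a) $\phi^{L,S}=0$ unless $I$ is isotropic. In that case $\phi^{L,S}$ is left invariant under $U_I(E_0)(\mathbb A)$.*

*(b) Suppose $S$ is injective with isotropic image, and $E_0=I\oplus E''\oplus I^*$. Then the restrictions of the functions $\phi^{L,S}$ to $\widetilde{SO}(E'')(\mathbb A)$ form a theta family. In particular, $\phi^{L,S}(1)\ne0$ for some $\phi$.*

*Proof.* The functional $\phi\mapsto\phi^{L,S}(1)$ factors through the twisted coinvariants at $v$. Lemma 3.3 gives the vanishing in (a), and invariance under $U_I(E_0)(F_v)$. Invariance under rational points and strong approximation complete (a). By Lemma 3.3(c), only nonvanishing remains to be shown in (b).

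Let $\dim L=1$. If the coefficient vanished on $\mathcal A$, then by Witt's theorem so would every nonconstant coefficient along $U_L$. Every $\phi$ would be left invariant under $U_L(\mathbb A)$ and its rational conjugates, hence under $-1\in\mu_4$. This is impossible.

In general, write $L=Fx\oplus L'$ and $y=Sx$. Fourier expansion along $U_x$ gives
$$\phi^{L,S}(1)=\int_{[U_L]}\sum_{y'\in y+L'}\phi^{x,y'}(u)\overline{\psi_S(u)}\,du.$$
Apply Lemma 8.1 to the line $Fx$, with $G=U_L$. The stabilizer of $y$ is $(U_x\cap U_L)U'$, as in Lemma 3.2. By (a), the integral over it is the $(L',S|_{L'})$-coefficient of the restriction of $\phi^{x,y}$. These restrictions form a theta family, so induction applies. ∎

**Theorem 8.3.** *Let $\dim V$ be odd, and let $\pi$ be a genuine cuspidal representation of $\widetilde{SO}(V)(\mathbb A)$. Take a datum on $W$ with $\operatorname{rk}f^2=\dim V$. If $\nabla W\not\cong V$, its coefficient vanishes on $\vartheta_W(\pi)$. Otherwise, fix an isometry $\nabla W\cong V$. The coefficient is then nonzero on $\vartheta_W(\pi)$ if and only if the coefficient of the descended datum is nonzero on $\pi$.*

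*Proof.* We follow the reduction in §7. At level $j$ we have the following objects:

* a theta family $\mathcal A_j$ on $E^j$;
* a subgroup $G_j=Q_j\rtimes SO(V^j)$ of $SO(V)$, with $Q_j$ unipotent;
* a homomorphism $\iota_j:G_j\to SO(E^j)$ which is the inclusion on $SO(V^j)$, maps $Q_j$ into $U_{W_j}(E^j)$, and has image commuting with $U^{j-1}$;
* a unitary automorphic character $\chi_j$ of $G_j(\mathbb A)$, trivial on $SO(V^j)(\mathbb A)$.

For $\phi\in\mathcal A_j$ and $\varphi\in\pi$, define
$$P_j(\phi,\varphi)=\int_{[G_j]}\int_{[U^j]}\phi(u\,\iota_jg)\,\overline{\psi_f(u)}\,\chi_j(g)\,\overline{\varphi(g)}\,du\,dg.$$
We start with $\mathcal A_s=\Theta$ and $Q_s=1$. Then $P_s$ is the coefficient of the lift.

Since $\dim V^j$ is odd, $G_j$ has no nontrivial algebraic characters. So $SO(V)/G_j$ is quasi-affine, and the heights on $[G_j]$ and $[SO(V)]$ are polynomially comparable [BP, Proposition A.1.1]. Hence cusp forms restrict to rapidly decreasing functions on $[G_j]$.

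Expand the $U_L(W^j)$-coefficient of $\phi$ as $\sum_T\phi^{L,f+T}$, with $L=W_j$.

*Levels $j\ge2$.* By Lemma 8.2(a) and the subgroup found in Case 1, only injective $T$ with isotropic image survive the integration over $[U^{j-1}]$. If there is no such $T$, then $P_j=0$. Otherwise they form one $SO(V^j)(F)$-orbit. Choose any $T=T_j$ in it.

Apply Lemma 8.1 to $G_j\times U^{j-1}$. The stabilizer of $f+T$ is $G_{j-1}\times U^{j-1}$, where $Q_{j-1}=Q_j\rtimes U_J(V^j)$. Put
$$\phi'(g)=\phi^{L,T}(g\gamma),\qquad g\in\widetilde{SO}(E^{j-1})(\mathbb A).$$
By Lemma 8.2(b), these functions form a theta family $\mathcal A_{j-1}$.

Take adelic points $u\in U^{j-1}$, $q\in Q_j$, $n\in U_J(V^j)$ and $h\in\widetilde{SO}(V^{j-1})$. By automorphy under $\gamma$, (7.2) and Lemma 8.2(a),
$$\phi^{L,f+T}(u\,\iota_j(q)\,nh)=\psi_{f+T}(\iota_jq)\,\phi'(u\,\kappa(n)h).$$
Set $\iota_{j-1}(qnh)=\kappa(n)h$ and $\chi_{j-1}(qnh)=\chi_j(q)\psi_{f+T}(\iota_jq)$. The latter is a character because $G_{j-1}$ fixes $f+T$. The integral over the stabilizer is now $P_{j-1}(\phi',\varphi)$. Thus $P_j\ne0$ if and only if $P_{j-1}\ne0$.

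*Level $j=1$.* By (7.1), $\dim V^1=r_0$. So the solutions $T_1$ of (7.3) are the isometries $(\nabla W)_0\to V^1$. If there are none, $P_1=0$. Otherwise they form two free $SO(V^1)(F)$-orbits, represented by $\pm T_1$. These lie in distinct adelic orbits.

The maps $T_s,\dots,T_1$ extend by duality to an isometry $\nabla W\to V$. Conversely, any isometry supplies valid choices at every level. The group $Q_1$ is the unipotent group of the descended datum.

By Lemma 8.1, $P_1\ne0$ if and only if, for one of the signs,
$$\phi^{W_1,f\pm T_1}(1)\int_{[Q_1]}\chi_1(q)\,\psi_{f\pm T_1}(\iota_1q)\,\overline{\varphi(q)}\,dq$$
is not identically zero. The first factor is nonzero for some $\phi$, by Lemma 8.2(b).

For the plus sign, the formula for $\kappa$ shows that the character in the integral is
$$\exp(T_{j+1}x\wedge w)\mapsto\psi(-\langle T_jfx,w\rangle)\qquad(x\in W_{j+1},\ w\in V^j).$$
This is $\psi_{\nabla f}$. The character for the minus sign is conjugate to it by the element of $SO(V)(F)$ equal to $1$ on $V^1$ and to $-1$ on its orthogonal complement. ∎

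## 9. Proofs of Theorem B and Corollary C

We use three known facts about automorphic functions on finite covers. A *Whittaker pair* $(H,f)$ consists of a rational semisimple element $H$ and an element $f$ with $[H,f]=-2f$. A datum gives such a pair, with $H$ twice the grading operator, and the coefficient of that pair is the $(U,\psi_f)$-coefficient.

**(F1)** If the coefficient of a Whittaker pair $(H,f)$ is nonzero, so is that of an $\mathfrak{sl}_2$-triple through $f$ [GGS1, Theorem C].

**(F2)** If the coefficient of a triple through $f$ is nonzero and its partition is maximal, then the coefficient of every Whittaker pair $(H,f)$ is nonzero [GGS2], [GGKPS, Theorem B].

**(F3)** If moreover the functions are cuspidal, then $f$ lies in no proper Levi subalgebra of an $F$-parabolic [GGS2].

Fact (F3) follows from (F2). Adding to $H$ a large central cocharacter of such a Levi subgroup would produce a coefficient containing a constant term.

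**Proof of Theorem B(1).** Take a triple of type $\lambda$ whose coefficient is nonzero on $\pi$. Write $V$ as an orthogonal sum of irreducible $\mathfrak{sl}_2$-modules $V(i)$ of dimensions $\lambda_i$.

Let $W(i)$ be the irreducible orthogonal module of dimension $\lambda_i+2$. Scale its form so that $\nabla W(i)\cong V(i)$ as data. The parts of degree zero of $V(i)$ and $W(i)$ carry opposite forms, so $V(i)\oplus W(i)$ is hyperbolic. Comparing Witt classes and dimensions gives
$$W\cong\bigoplus_iW(i)\oplus D,$$
with $D$ split of dimension $4p+q$.

Grade $D=D_1\oplus D_0\oplus D_{-1}$ with $\dim D_1=p$. Let $f:D_1\to D_0$ be injective with isotropic image, and extend it to a skew operator of degree $-1$. Its square is zero and its Jordan type is $(2^{2p},1^q)$.

We obtain a datum on $W$ of type $\lambda'$ whose descent is the given datum on $V$. Theorem 8.3 and (F1) show that $\lambda'$ supports the lift. ∎

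**Proof of Theorem B(2).** Let $\mu\ge\lambda'$ be maximal for the lift, and take a triple $(e,h,f)$ of type $\mu$ with nonzero coefficient. Write $W=\bigoplus_aM_a\otimes S_a$, where $S_a$ is irreducible of dimension $a$.

For odd $a$, grade the summand by $h/2$. For even $a$, the space $M_a$ is symplectic. Choose a polarization $M_a=M_a^+\oplus M_a^-$ and grade $M_a^\pm\otimes S_a$ by $(h\pm1)/2$. The kernel of $f$ lies in nonpositive degrees, so this is a datum. By (F2), its coefficient on the lift is nonzero.

In particular, the corresponding twisted coinvariants of $\Theta_v$ are nonzero. Proposition 7.1 gives $\operatorname{rk}f^2\le\dim V$. Dominance of partitions is equivalent to comparison of the ranks of all powers, so $\mu\ge\lambda'$ gives the reverse inequality.

Theorem 8.3 and (F1) now show that the partition of $\nabla f$ supports $\pi$. By (7.1) it dominates $\lambda$, so it equals $\lambda$. Hence $\mu$ consists of the parts $\lambda_i+2$, an even number of twos, and some ones. The largest such partition is $\lambda'$, so $\mu=\lambda'$. ∎

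**Proof of Corollary C.** Take a triple of maximal type $\lambda$ for $\pi$ with nonzero coefficient, and write $V=\bigoplus_aM_a\otimes S_a$. By (F3), its centralizer contains no nontrivial split torus. Thus $M_a=0$ for even $a$, and $M_a$ is anisotropic for odd $a$.

Since $\mu_4\subset F$, the field is totally imaginary. By the Hasse–Minkowski theorem, $\dim M_a\le4$. (Jiang and Liu [JL] use the same observation for symplectic groups.) Write $l=4t+r$ with $0\le r<4$. Then
$$2k+1\ge4\big(1+3+\cdots+(2t-1)\big)+r(2t+1)\ge l^2/4.$$

Theorem B gives $m(\pi)\le2k+2+2l$.

Conversely, suppose $\vartheta_W(\pi)\ne0$. Then $\pi_v$ is a quotient of $\Theta_v$. So $\Theta_v$ has nonzero coinvariants for the datum on $V$ given by our triple. Proposition 7.1, with $V$ and $W$ interchanged, gives
$$\dim W\ge\operatorname{rk}f^2\ge2k+1-2l.$$
Since $\dim W$ is even, $m(\pi)\ge2k+2-2l$. ∎
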